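\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{a4wide}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\A}{\mathcal A}
\newcommand{\V}{\mathcal V}
\newcommand{\U}{\mathcal U}
\newcommand{\E}{\mathbb E}
\newcommand{\ac}{\mathrm a}
\newcommand{\sg}{\mathrm s}
\newcommand{\id}{\mathrm{id}}
\newcommand{\BV}{\mathrm{BV}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Fid}{Fid}
\title[Lipschitz embeddings and isomorphisms of preduals]
{Lipschitz embeddings and Lipschitz isomorphisms of preduals of
von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
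\begin{abstract}
A separable Banach space admits a bi-Lipschitz embedding into the predual
of a von Neumann algebra if and only if it admits a linear one. If
\(N\cong\mathbb M_2(N)\) has separable predual, then \(N_*\) is determined
by its Lipschitz structure among Banach spaces complemented in their
biduals. In particular, flows of weights classify the preduals of
hyperfinite type III algebras up to Lipschitz isomorphism. The main tool is
a noncommutative version of Alberti's rank-one theorem.
\end{abstract}
\maketitle

\section{Introduction}

A Lipschitz map from a separable Banach space into a space with the
Radon--Nikod\'ym property has points of G\^ateaux differentiability.
A bi-Lipschitz embedding into such a space can therefore be replaced by a
linear one \cite[Chapters~6 and~7]{BL}. This fails for general targets.
Every separable metric space admits a bi-Lipschitz embedding into \(c_0\)
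\cite{Aharoni}, and it was shown recently that Lipschitz isomorphic
separable Banach spaces need not be linearly isomorphic \cite{OpenAI}.
The space \(L_1(0,1)\) lacks the Radon--Nikod\'ym property, but it follows
from the work of Heinrich and Mankiewicz \cite{HeM} that bi-Lipschitz
embeddings of separable spaces into it can still be linearized. One may ask
the same for noncommutative \(L_1\)-spaces, that is, for preduals of
von Neumann algebras.

Much is now known about the linear structure of these spaces.
Haagerup, Rosenthal and Sukochev \cite{HRS} showed that the trace class
does not embed into the predual of a finite algebra, and they classified the
separable \(L_p\)-spaces of hyperfinite semifinite algebras.
Huang and Sukochev \cite{HS} proved that a type~III predual does not embed
into a semifinite one. Gao, Huang and Zhu \cite[Theorem~1.1]{GHZ} classified
the separable \(L_p\)-spaces of hyperfinite type~III algebras by equivariant
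Markov maps between flows of weights.

For \(1<p<\infty\), these classifications pass to the Lipschitz category by
reflexivity. At \(p=1\) the standard methods do not apply, since \(N_*\) has
the Radon--Nikod\'ym property only when \(N\) is atomic.
Weak\(^*\) differentiation \cite{HeM} produces an embedding into the bidual
\(N^*\), and the linearization theorem of Johnson, Maurey and Schechtman
\cite{JMS} concerns finite-dimensional spaces. Both give local information.
This suffices for \(L_1(0,1)\), because every separable space finitely
representable in \(L_1(0,1)\) embeds into it. It cannot detect the
distinctions above: the preduals of all infinite-dimensional hyperfinite
factors are finitely representable in one another.

We show that bi-Lipschitz embeddings into an arbitrary predual can
nevertheless be linearized (Theorem~\ref{thm:main}). Consequently, the
non-embedding theorems of \cite{HRS,HS} and the classification of \cite{GHZ}
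hold for Lipschitz maps at \(p=1\)
(Corollaries~\ref{cor:nonembedding} and~\ref{cor:flows}).

As in the work of Cheeger and Kleiner \cite{CK} on maps into \(L_1(0,1)\),
we regard a Lipschitz map as a function of bounded variation. Its derivative
has an absolutely continuous part, with values in \(N_*\), and a singular
part, which may carry all of the norm. The isometry
\(t\mapsto1_{(0,t)}\) is an example. The point is that the singular part is
always commutative (Theorem~\ref{thm:rank-one}). For matrix algebras this is
the rank-one theorem of G.~Alberti \cite{GAlberti}. The proofs in
\cite{GAlberti,DPR,MV} rely on blow-ups at a point or on sets of finite
perimeter, which are not available here. We use instead the heat flow, with
Uhlmann's fidelity \cite{Uhlmann} as a Bellman function. A martingale
analogue of the classical theorem appears in \cite{ASW}.

Unless complex linearity is specified, Banach spaces and linear maps are
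considered over \(\mathbb R\). The notation \(X\hookrightarrow Y\) means that
\(X\) is linearly isomorphic to a subspace of \(Y\), and \(X\simeq Y\) means
that the two spaces are linearly isomorphic. The distortion of an injective
map \(f\) is \(\Lip(f)\Lip(f^{-1})\). We abbreviate the real space
\(L_1(0,1)\) to \(L_1\), and we fix a free ultrafilter \(\U\) on \(\mathbb N\).
For a functional \(\varphi\) on a \(C^*\)-algebra, put
\((a\varphi b)(x)=\varphi(bxa)\) and \(\varphi^*(x)=\overline{\varphi(x^*)}\).
Support projections are denoted by \(s(\cdot)\).

Recall that every predual is complemented in its bidual, and hence so is
each of its complemented subspaces. The condition \(N\cong\mathbb M_2(N)\)
below holds for all properly infinite algebras and all McDuff factors,
including the hyperfinite \(\mathrm{II}_1\) factor \(R\).

\begin{theorem}\label{thm:main}
Let \(N\) be a von Neumann algebra and let \(X\) be a separable Banach space.
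\begin{enumerate}
\item The space \(X\) admits a bi-Lipschitz embedding into \(N_*\) if and only
if \(X\hookrightarrow N_*\). Moreover, a bi-Lipschitz embedding of distortion
\(D\) yields a linear embedding into \(N_*\oplus_1L_1\) of distortion at
most \(D\).
\item Suppose that \(X\) is complemented in \(X^{**}\). If \(\id_X\) factors
through \(N_*\) by Lipschitz maps, then \(X\) is linearly isomorphic to a
complemented subspace of \(N_*\).
\item Suppose that \(X\) is complemented in \(X^{**}\) and that
\(N\cong\mathbb M_2(N)\). If \(X\) is Lipschitz isomorphic to \(N_*\), then
\(X\simeq N_*\).
\end{enumerate}
\end{theorem}

\section{Recovering a commutative \(L_1\)-space from a singular derivative}

\subsection{Functions of bounded variation with values in a predual}
\label{subsec:bv}
In this section \(N\) is any von Neumann algebra, and subspaces of
functionals are complex unless stated otherwise. Let
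\(\mathbb T=\mathbb R/2\mathbb Z\), let \(I\) be \(\mathbb N\) or a finite
initial segment of \(\mathbb N\), and let \(m\) be normalized Haar measure on
\(\Omega=\mathbb T^I\). Put
\[
 \A=C(\Omega;N),\qquad W=\A^{**},\qquad Z=Z(W),
\]
where the functions in \(\A\) are norm continuous. The algebra
\(\mathcal P\) of trigonometric polynomials with coefficients in \(N\) is dense
in \(\A\). A closed \(\A\)-subbimodule of \(\A^*=W_*\), or of
\(W_*\oplus W_*\), is a \(W\)-subbimodule, because its annihilator is
weak\(^*\) closed. The closed subbimodules of \(W_*\) are the spaces \(cW_*\),
with \(c\in Z\) a projection \cite[Theorem~III.2.7]{Takesaki}.
We use the following constructions.
\begin{enumerate}
\item Integration embeds the Bochner space \(L_1(\Omega;N_*)\) isometrically
into \(\A^*\) as a subbimodule. Thus, \(L_1(\Omega;N_*)=zW_*\) for a
projection \(z\in Z\). Write \(\varphi^\ac=z\varphi\) and
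\(\varphi^\sg=(1-z)\varphi\), so that
\(\|\varphi\|=\|\varphi^\ac\|+\|\varphi^\sg\|\). We call \(\varphi\)
\emph{singular} if \(\varphi^\ac=0\).
\item For \(\eta\in W_*\) and \(\xi\in Z\), polar decomposition gives
\(\|\xi\eta\|=|\eta|(|\xi|)\). Hence, the norm closure
\[
 \mathcal L(\eta)=\overline{\{\xi\eta:\xi=\xi^*\in Z\}}
\]
is isometric to a real commutative \(L_1\)-space. It is invariant under
self-adjoint elements of \(Z\). Since \(C(\Omega)\) is central in \(\A\),
every bounded Borel function \(\chi\) on \(\Omega\) defines an element of
\(Z\). We have \(\|\chi\eta\|=\int|\chi|\,d\nu_\eta\), where \(\nu_\eta\) is
the Radon measure representing \(|\eta|\) on \(C(\Omega)\).
\item Let \(\V\) consist of the \(\varphi\in\A^*\) for which
\(x\mapsto\varphi(\chi\otimes x)\) is normal on \(N\) for every
\(\chi\in C(\Omega)\). This is a closed subbimodule containing
\(L_1(\Omega;N_*)\). In particular, it contains the Jordan parts of its
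self-adjoint elements. Let \(k_n\) be the product of the Fej\'er kernels of
order \(n\) in the variables \(\omega_j\), \(j\in I\), \(j\le n\), and put
\((\Pi_n\varphi)(a)=\varphi(k_n*a)\). The maps \(\Pi_n\) are positive
contractions, and \(\Pi_n\varphi\to\varphi\) weak\(^*\). For \(\varphi\in\V\),
the functional \(\Pi_n\varphi\) is the \(N_*\)-valued trigonometric polynomial
\[
 (\Pi_n\varphi)(\omega)(x)=\varphi\bigl(k_n(\omega-\cdot)\otimes x\bigr)
 \qquad(\omega\in\Omega,\ x\in N).
\]
\item For a functional \(\varphi\) on \(\mathcal P\) and \(k\in I\), define
\((D_k\varphi)(a)=-\varphi(\partial_ka)\), \(a\in\mathcal P\).
Let \(\BV\) be the space of all \(h\in L_1(\Omega;N_*)\) such that every
\(D_kh\) extends to an element of \(\A^*\). These extensions belong to \(\V\).
If \(h\in\BV\) and \(a\in\mathcal P\), then \(h^*,ah,ha\in\BV\), and
\(D_k(ah)=aD_kh+(\partial_ka)h\). The last term belongs to
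\(L_1(\Omega;N_*)\). The same holds on the right, so
\begin{equation}\label{eq:leibniz}
 (D_k(ah))^\sg=a(D_kh)^\sg,\qquad (D_k(ha))^\sg=(D_kh)^\sg a.
\end{equation}
\end{enumerate}

\begin{theorem}[Noncommutative rank-one theorem]\label{thm:rank-one}
For every \(h\in\BV\), there is a singular functional \(\eta\in\V\) such that
\((D_kh)^\sg\in\mathcal L(\eta)\) for all \(k\in I\).
\end{theorem}

If \(N=\mathbb M_n\), then \(Z=C(\Omega)^{**}\). The theorem then says that
the singular partial derivatives are real scalar multiples of one
matrix-valued measure, which is Alberti's theorem. There is nothing to prove
when \(I=\{1\}\), so we assume \(1,2\in I\) for the rest of the section.

\subsection{A heat flow estimate for the fidelity}\label{subsec:fidelity}
For positive \(\varphi,\psi\in\A^*\), put
\begin{equation}\label{eq:fidelity}
 \Fid(\varphi,\psi)=\tfrac12\inf\bigl\{\varphi(a)+\psi(a^{-1}):
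       a\in\A\text{ positive and invertible}\bigr\}.
\end{equation}
By a theorem of P.~M.~Alberti \cite{PAlberti}, this is the square root of
Uhlmann's transition probability. We only use the definition
\eqref{eq:fidelity}. It shows that \(\Fid\) is weak\(^*\) upper
semicontinuous, and scalar \(a\) give
\begin{equation}\label{eq:fidelity-bound}
 \Fid(\varphi,\psi)\le(\|\varphi\|\|\psi\|)^{1/2}.
\end{equation}
The infimum does not change if \(a\) ranges over \(W\). Indeed, by Kaplansky's
theorem, an element of \(W\) between \(\varepsilon1\) and
\(\varepsilon^{-1}1\) is a strong limit of elements of \(\A\) with the same
bounds, and their inverses also converge strongly. Replacing \(a\) by
\(ca+\varepsilon(1-c)\), we obtain
\begin{equation}\label{eq:fidelity-central}
 \Fid(\varphi,\psi)=\Fid(c\varphi,\psi)
 \qquad(c\in Z\text{ a projection},\ c\psi=\psi).
\end{equation}

Let \(\Delta=\partial_1^2+\partial_2^2\), and let \(P_t=e^{t\Delta}\) be the
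heat semigroup in the first two variables. It acts on \(\A^*\) by
\((P_t\varphi)(a)=\varphi(P_ta)\), and \(P_t\varphi\to\varphi\) weak\(^*\) as
\(t\to0\).

\begin{proposition}\label{prop:heat}
Let \(\sigma,v_1,\ldots,v_r\in\V\) be positive, and put \(v=\sum_jv_j\) and
\(w=\sigma+v\). Suppose that there are real numbers \(c_{ijk}\) with
\begin{equation}\label{eq:subordination}
 D_iw=\sum_{j=1}^r\sum_{k=1}^2c_{ijk}D_kv_j\qquad(i=1,2),
\end{equation}
and let \(K=\sum_{i,j,k}c_{ijk}^2\). Then
\begin{equation}\label{eq:heat-fidelity}
 \|\sigma\|\le\Fid(w,P_{2t}\sigma)+K\sqrt r\,\Fid(P_tv,P_t\sigma)
 \qquad(t>0).
\end{equation}
\end{proposition}

\begin{proof}
It suffices to prove that, for positive invertible \(a,b\in\A\),
\begin{equation}\label{eq:heat-tested}
 2\sigma(1)\le w(a)+(P_{2t}\sigma)(a^{-1})
       +K\bigl((P_tv)(b)+r(P_t\sigma)(b^{-1})\bigr).
\end{equation}
Indeed, we may then replace \(b\) by \(\sqrt r\,b\) and take infima.
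The maps \(\Pi_n\) commute with \(D_k\) and \(P_t\), and
\eqref{eq:heat-tested} passes to weak\(^*\) limits. We may therefore assume
that \(\sigma\) and the \(v_j\) are trigonometric polynomials with values in
\(N_*^+\).

\smallskip
\noindent\emph{The tracial case.}
Suppose first that \(N\) has a faithful normal tracial state \(\tau\), and that
all coefficients of these polynomials have bounded densities. We identify
functionals with their densities. Fix \(\omega_0\in\Omega\) and \(\delta>0\),
and put
\[
 d=(P_t\sigma)(\omega_0),\qquad
 \Psi(y)=\tau\bigl((\delta1+d^{1/2}yd^{1/2})^{1/2}\bigr)\quad(y\in N_+).
\]
The function \(\Psi\) extends smoothly to a norm neighborhood of \(N_+\) in the
self-adjoint part of \(N\). For \(x=x^*\in N\), write
\[
 Y=\delta1+d^{1/2}yd^{1/2},\qquad H=d^{1/2}xd^{1/2},\qquad
 R_\lambda=(\lambda1+Y)^{-1}.
\]
We have \(\Psi'(y)x=\frac12\tau(Y^{-1/2}H)\) and
\(Y^{-1/2}=\pi^{-1}\int_0^\infty R_\lambda\lambda^{-1/2}\,d\lambda\).
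A second differentiation gives
\begin{equation}\label{eq:hessian}
 Q_y(x):=-\Psi''(y)(x,x)
 =\frac1{2\pi}\int_0^\infty\tau(R_\lambda HR_\lambda H)
      \lambda^{-1/2}\,d\lambda.
\end{equation}
Thus, \(Q_y\) is a positive semidefinite quadratic form. It decreases when
\(y\) increases. Indeed, if \(y\le y'\), then the corresponding resolvents
satisfy \(0\le R'_\lambda\le R_\lambda\), and hence
\[
 \tau(R'_\lambda HR'_\lambda H)\le\tau(R_\lambda HR'_\lambda H)
 \le\tau(R_\lambda HR_\lambda H).
\]

Let \(u\) be a trigonometric polynomial with values in \(N_+\).
By the chain rule,
\[
 \frac{d}{ds}P_{t-s}(\Psi\circ P_su)
 =P_{t-s}\Bigl(\sum_{i=1}^2Q_{P_su}(\partial_iP_su)\Bigr)
 \qquad(0<s<t).
\]
Integrating in \(s\), we obtain
\begin{equation}\label{eq:jensen-gap}
 \begin{aligned}
 G(u)&:=\Psi\bigl((P_tu)(\omega_0)\bigr)-P_t(\Psi\circ u)(\omega_0)\\
 &\phantom{:}=\int_0^tP_{t-s}\Bigl(\sum_{i=1}^2
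       Q_{P_su}(\partial_iP_su)\Bigr)(\omega_0)\,ds.
 \end{aligned}
\end{equation}
The relation \eqref{eq:subordination} is preserved by \(P_s\), and
\(P_sv_j\le P_sw\). The Cauchy--Schwarz inequality and the monotonicity of
\(Q\) therefore give, at each point of \(\Omega\),
\[
 \sum_iQ_{P_sw}(\partial_iP_sw)
 \le K\sum_{j,k}Q_{P_sw}(\partial_kP_sv_j)
 \le K\sum_{j,k}Q_{P_sv_j}(\partial_kP_sv_j).
\]
By \eqref{eq:jensen-gap}, we have \(G(w)\le K\sum_jG(v_j)\). Since
\(\Psi\ge0\), it follows that
\begin{equation}\label{eq:gap-comparison}
 \Psi\bigl((P_tw)(\omega_0)\bigr)\le P_t(\Psi\circ w)(\omega_0)
       +K\sum_j\Psi\bigl((P_tv_j)(\omega_0)\bigr).
\end{equation}
The left side is at least \(\tau(d)\), because \((P_tw)(\omega_0)\ge d\).
As \(\delta\to0\), the function \(\Psi(y)\) converges uniformly to
\(\|y^{1/2}d^{1/2}\|_1\). For positive invertible \(x\in N\), H\"older's
inequality gives
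\[
 2\|y^{1/2}d^{1/2}\|_1\le2\|y^{1/2}x^{1/2}\|_2\|x^{-1/2}d^{1/2}\|_2
 \le\tau(yx)+\tau(dx^{-1}).
\]
Use this with \((y,x)=(w(\omega),a(\omega))\) in the first term on the right of
\eqref{eq:gap-comparison}, and with \(x=b(\omega_0)\) in the other terms.
The result is that
\[
 2\tau(P_t\sigma)\le P_t\bigl(\tau(wa)\bigr)
   +\tau\bigl((P_t\sigma)P_t(a^{-1})\bigr)
   +K\Bigl(\tau\bigl((P_tv)b\bigr)+r\tau\bigl((P_t\sigma)b^{-1}\bigr)\Bigr)
\]
at the arbitrary point \(\omega_0\). Integration over \(\Omega\) proves
\eqref{eq:heat-tested}.

\smallskip
\noindent\emph{Reduction to the tracial case.}
For general \(N\), put \(\rho=\int w\,dm\in N_*^+\) and \(e=s(\rho)\).
We may assume that \(\rho\ne0\). The real and imaginary parts of all
coefficients of \(\sigma\) and the \(v_j\) lie between \(-\rho\) and \(\rho\).
Haagerup's reduction theorem \cite[Theorem~2.1]{HJX} provides a von Neumann
algebra \(\mathcal R\supset eNe\), a faithful normal conditional expectation
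\(\Phi:\mathcal R\to eNe\), and an increasing sequence of finite subalgebras
\(\mathcal R_n\) with weak\(^*\) dense union. Each \(\mathcal R_n\) is the range
of a normal conditional expectation \(\Phi_n\) preserving \(\rho\circ\Phi\).
In particular, \(\Phi_n(x)\to x\) strongly for \(x\in\mathcal R\).

Choose a faithful normal tracial state on \(\mathcal R_n\), and let \(d_n\) be
the density of \(\rho\circ\Phi|_{\mathcal R_n}\). Let \(q_n\) be a spectral
projection of \(d_n\) such that \(q_nd_n\) is bounded and
\(\rho(\Phi(1-q_n))<1/n\). Then \(q_n\to1\) strongly. Define
\[
 \begin{aligned}
 \Theta_n&:N_*\longrightarrow(\mathcal R_n)_*,&
 (\Theta_n\psi)(x)&=\psi(\Phi(q_nxq_n)),\\
 \Gamma_n&:N\longrightarrow\mathcal R_n,&
 \Gamma_n(x)&=\Phi_n(exe).
 \end{aligned}
\]
The map \(\Theta_n\) is a positive contraction, and \(\Theta_n\rho\) has bounded
density. Hence, the tracial case applies to \(\Theta_n\circ\sigma\) and
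\(\Theta_n\circ v_j\), with test functions \(\Gamma_n\circ a\) and
\(\Gamma_n\circ b\). Since \(\Gamma_n\) is unital and completely positive, we
have \(\Gamma_n(x)^{-1}\le\Gamma_n(x^{-1})\) for positive invertible \(x\)
\cite{Choi}. Finally, \((\Theta_n\psi)(\Gamma_n(x))\to\psi(x)\) whenever
\(\psi=e\psi e\) and \(x\in N\). Dominated convergence on \(\Omega\) now gives
\eqref{eq:heat-tested}.
\end{proof}

\begin{lemma}\label{lem:two-directions}
There is an absolute constant \(C\) with the following property.
Let \(\sigma\in\V\) be positive and singular, with
\(P_t\sigma\in L_1(\Omega;N_*)\) for every \(t>0\). If
\(\psi_1,\ldots,\psi_4\in\V\) are self-adjoint and
\begin{equation}\label{eq:curl}
 D_2\sigma=D_1\psi_2-D_2\psi_1,\qquad D_1\sigma=D_2\psi_3-D_1\psi_4,
\end{equation}
then \(\|\sigma\|\le C\sum_j\|\psi_j^\sg\|\).
\end{lemma}

\begin{proof}
Let \(v_1,\ldots,v_8\) be the positive and negative parts of the \(\psi_j\), and
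define \(v,w\) as in Proposition~\ref{prop:heat}. Then
\(\|v^\sg\|=\sum_j\|\psi_j^\sg\|\). By \eqref{eq:curl}, the relation
\eqref{eq:subordination} holds with absolute constants \(c_{ijk}\).
Since \(zP_{2t}\sigma=P_{2t}\sigma\), equation~\eqref{eq:fidelity-central}
allows us to replace \(w\) by \(w^\ac\) in \eqref{eq:heat-fidelity}.
Letting \(t\to0\) and using upper semicontinuity, we obtain
\[
 \|\sigma\|\le\Fid(w^\ac,\sigma)+K\sqrt8\,\Fid(v,\sigma).
\]
Now apply \eqref{eq:fidelity-central} with \(c=1-z\). The first term vanishes.
By \eqref{eq:fidelity-bound}, the second is at most
\(K(8\|v^\sg\|\|\sigma\|)^{1/2}\). Thus, we may take \(C=8K^2\).
\end{proof}

\subsection{The bimodule of singular gradients}

The bimodule \(\mathcal G\) below plays the role of the bundle of normal
directions in \cite{GAlberti}.

\begin{proof}[Proof of Theorem~\ref{thm:rank-one}]
Let \(\mathcal G\subset W_*\oplus W_*\) be the norm closure of
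\[
 \bigl\{\bigl((D_1u)^\sg,(D_2u)^\sg\bigr):u\in\BV\bigr\}.
\]
By \eqref{eq:leibniz}, this is a \(W\)-subbimodule, and it is invariant under
adjoints. For \(u\in\BV\), \(i=1,2\) and \(t>0\), we have
\[
 P_t\bigl((D_iu)^\sg\bigr)=\partial_iP_tu-P_t\bigl((D_iu)^\ac\bigr)
 \in L_1(\Omega;N_*).
\]
Consequently, each component \(\varphi\) of an element of \(\mathcal G\) is
singular, belongs to \(\V\), and satisfies \(P_t\varphi\in L_1(\Omega;N_*)\).

\smallskip
\noindent\emph{The annihilator of \(\mathcal G\).}
Regard \(\mathcal G^\perp\subset W\oplus W\) as a space of row vectors.
The matrices whose two rows belong to \(\mathcal G^\perp\) form a weak\(^*\)
closed left ideal of \(\mathbb M_2(W)\). This ideal equals
\(\mathbb M_2(W)p\) for a unique projection \(p=(p_{ij})\). It is invariant under
right multiplication by \(1\otimes y\) for every unitary \(y\in W\).
Hence, \(p\) commutes with \(1\otimes W\), and all \(p_{ij}\) belong to \(Z\).

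Put \(c=1-s(p_{11}+p_{22})\). We claim that \(c=0\). Since \(cp=0\), we have
\(c\,\mathcal G^\perp=0\), and therefore \(cW_*\oplus cW_*\subset\mathcal G\).
Let \(\sigma\in cW_*\) be positive and let \(\varepsilon>0\). Both \((\sigma,0)\)
and \((0,\sigma)\) belong to \(\mathcal G\). Thus, there are \(u,u'\in\BV\) such
that the singular parts of
\[
 \psi_1=D_1u-\sigma,\qquad\psi_2=D_2u,\qquad
 \psi_3=D_1u',\qquad\psi_4=D_2u'-\sigma
\]
have norm less than \(\varepsilon\). Passing to real parts, we may take \(u\) and
\(u'\) self-adjoint. The identity \(D_1D_2=D_2D_1\) gives \eqref{eq:curl}.
By Lemma~\ref{lem:two-directions}, we have \(\|\sigma\|\le4C\varepsilon\).
Hence, \(\sigma=0\), which proves the claim.

The rows of \(p\) belong to \(\mathcal G^\perp\), and so do their real parts.
With \(q=s(p_{11})\), put
\[
 (\alpha,\beta)=q\,(p_{11},\operatorname{Re}p_{12})
       +(1-q)(\operatorname{Re}p_{21},p_{22})\in\mathcal G^\perp.
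\]
The elements \(\alpha,\beta\in Z\) are self-adjoint, and
\(s(\alpha^2+\beta^2)=1\) by the claim. Since
\((\alpha x,\beta x)\in\mathcal G^\perp\) for all \(x\in W\), we have
\(\alpha\varphi+\beta\varphi'=0\) for every \((\varphi,\varphi')\in\mathcal G\).

\smallskip
\noindent\emph{Construction of \(\eta\).}
Put \(\varphi_k=(D_kh)^\sg\), and let \(c_k\in Z\) be the smallest projection
with \(c_k\varphi_k=\varphi_k\). The preceding argument applies to any two
coordinates \(k\ne l\). It gives self-adjoint \(\alpha,\beta\in Z\) with
\[
 \alpha\varphi_k+\beta\varphi_l=0,\qquad s(\alpha^2+\beta^2)=1.
\]
Then \((1-s(\beta))\alpha\varphi_k=0\) and \(1-s(\beta)\le s(\alpha)\), so
\(c_k\le s(\beta)\). With \(r_n=1_{(1/n,\infty)}(|\beta|)\), it follows that
\[
 c_k\varphi_l=\lim_nc_kr_n\varphi_l
 =-\lim_n(r_n\beta^{-1}\alpha)\varphi_k\in\mathcal L(\varphi_k).
\]
The conclusion also holds for \(l=k\). Define orthogonal projections
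\(c'_k=c_k\prod_{j<k}(1-c_j)\), and put
\[
 \eta=\sum_{k\in I}\frac{2^{-k}}{1+\|\varphi_k\|}\,c'_k\varphi_k.
\]
This functional is singular and belongs to \(\V\). We have
\(c'_k\varphi_l\in\mathcal L(c'_k\varphi_k)\subset\mathcal L(\eta)\) for all
\(k,l\). Since \(\varphi_l=\sum_{k\le l}c'_k\varphi_l\), the theorem follows.
\end{proof}

\section{Realizing a Lipschitz factorization by linear maps}

In this section, \(N\) has separable predual, \(X\ne0\) is a separable Banach
space, and \(Y\) is any Banach space. We fix Lipschitz maps
\[
 f:X\longrightarrow N_*,\qquad g:N_*\longrightarrow Y
\]
whose composition \(A=g\circ f\) is linear. We regard \(Y\) as a subspace of
\(Y^{**}\).

\subsection{The derivative of a Lipschitz map}
Choose a linearly independent family \((x_k)_{k\in I}\) whose span \(X_0\) is
dense in \(X\), with \(\sum_k\|x_k\|<\infty\). We use the notation of
Subsection~\ref{subsec:bv} for this set \(I\). Define
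\(\theta:\mathbb T\to[0,1]\) by \(\theta(s)=|s|\) for \(|s|\le1\), and put
\[
 \zeta(\omega)=\sum_{k\in I}\theta(\omega_k)x_k,\qquad
 h=f\circ\zeta\in C(\Omega;N_*).
\]
Let \(\epsilon_k:\Omega\to\{-1,1\}\) be a Borel function that equals
\(\theta'(\omega_k)\) wherever this derivative exists.

\begin{lemma}\label{lem:derivative}
We have \(h\in\BV\). For \(x=\sum_kc_kx_k\in X_0\), put
\(\mu_x=\sum_kc_k\epsilon_kD_kh\in\V\). Then
\begin{equation}\label{eq:derivative-bound}
 \|\chi\mu_x\|\le\Lip(f)\|x\|\int|\chi|\,dm
\end{equation}
for every bounded Borel function \(\chi\). There is \(\eta\in\V\) such that
\(\mu_x^\sg\in\mathcal L(\eta)\) for all \(x\in X_0\).
\end{lemma}

\begin{proof}
For a finitely supported real family \(b=(b_k)\), the difference quotients
\[
 h_{b,t}(\omega)=t^{-1}\bigl(h(\omega+tb)-h(\omega)\bigr)\qquad(t>0)
\]
are bounded by \(\Lip(f)\sum_k|b_k|\|x_k\|\). As \(t\to0\), they converge to
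\(\sum_kb_kD_kh\) on \(\mathcal P\), and hence weak\(^*\) in \(\A^*\).
Thus, \(h\in\BV\), and the measures \(\nu_{D_kh}\) are bounded by multiples of
\(m\). It follows that \(\nu_{\mu_x}\ll m\).

Suppose that \(c_k=0\) for \(k>n\). Up to a null set, \(\Omega\) is the union of
\(2^n\) open boxes on which \(\epsilon_1,\ldots,\epsilon_n\) are constant.
Fix one of them, and put \(b_k=c_k\epsilon_k\) there. Let \(\chi\ge0\) be
continuous with compact support in this box. For small \(t\), we have
\(\zeta(\omega+tb)=\zeta(\omega)+tx\) on the support of \(\chi\), and therefore
\(\|h_{b,t}(\omega)\|\le\Lip(f)\|x\|\) there. Since
\(\chi h_{b,t}\to\chi\mu_x\) weak\(^*\), inequality \eqref{eq:derivative-bound}
holds for such \(\chi\). Hence, \(\nu_{\mu_x}\le\Lip(f)\|x\|\,m\), which is
\eqref{eq:derivative-bound}. The last assertion follows from
Theorem~\ref{thm:rank-one}, because each \(\epsilon_k\) is a self-adjoint
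element of \(Z\).
\end{proof}

\subsection{From a chain rule to a linear factorization}
The next lemma follows the idea of \cite{JMS}: we smooth the two factors
separately and integrate the chain rule.

\begin{lemma}\label{lem:chain}
There is a linear map \(S:\V\to Y^{**}\) with \(\|S\|\le\Lip(g)\) such that
\begin{equation}\label{eq:chain}
 S(\chi\mu_x)=\Bigl(\int\chi\,dm\Bigr)Ax
\end{equation}
for every \(x\in X_0\) and every bounded real Borel function \(\chi\).
If \(g\) is invariant under translations by a closed subspace \(H\subset N_*\),
then \(S\) vanishes on \(L_1(\Omega;H)\).
\end{lemma}

\begin{proof}
Choose \((y_j)\) with dense real span in \(N_*\) and \(\sum_j\|y_j\|\le1\).
Let \(\phi\) be a smooth probability density supported in \([-1,1]\), and define
\[
 g_n(y)=\int g\Bigl(y+\frac1n\sum_jt_jy_j\Bigr)\prod_j\phi(t_j)\,dt_j
 \qquad(y\in N_*).
\]
Then \(\Lip(g_n)\le\Lip(g)\), and \(g_n\to g\) uniformly. Differentiation in the
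direction \(y_j\) falls on \(\phi(t_j)\), so the corresponding derivative exists
everywhere and is continuous. By density and the Lipschitz bound, \(g_n\) is
G\^ateaux differentiable everywhere, \(\|g_n'(y)\|\le\Lip(g)\), and
\((y,y')\mapsto g_n'(y)y'\) is continuous.

Put \(h_n=\Pi_nh\), so that \(h_n\to h\) uniformly. For \(\varphi\in\V\), define
\[
 S_n\varphi=\int_\Omega g_n'(h_n(\omega))\,(\Pi_n\varphi)(\omega)\,dm(\omega),
 \qquad
 S\varphi=w^*\text{-}\lim_{n\to\U}S_n\varphi.
\]
These maps are linear and have norm at most \(\Lip(g)\). If \(g\) is invariant
under \(H\), then every \(g_n'(y)\) vanishes on \(H\). This proves the last
assertion.

Let \(\chi\) be a real trigonometric polynomial. We have
\(\Pi_nD_kh=\partial_kh_n\), and
\[
 \|\Pi_n(\chi D_kh)-\chi\,\partial_kh_n\|
 \le\|D_kh\|\sup_\omega\int k_n(\omega')
       |\chi(\omega)-\chi(\omega-\omega')|\,dm(\omega')\longrightarrow0.
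\]
The chain rule and integration by parts give
\[
 S_n(\chi D_kh)=\int\chi\,\partial_k(g_n\circ h_n)\,dm+o(1)
 =-\int(\partial_k\chi)\,g_n\circ h_n\,dm+o(1).
\]
Since \(g_n\circ h_n\to A\circ\zeta\) uniformly, we obtain
\[
 S(\chi D_kh)=-\int(\partial_k\chi)\,A\circ\zeta\,dm
 =\Bigl(\int\chi\epsilon_k\,dm\Bigr)Ax_k.
\]
By \eqref{eq:derivative-bound}, both sides are continuous in \(\chi\) for the
norm of \(L_1(m)\). The identity therefore holds for all bounded real Borel
functions. Replacing \(\chi\) by \(\chi\epsilon_k\) proves \eqref{eq:chain}.
\end{proof}

\begin{proposition}\label{prop:factorization}
There are linear maps
\[
 J=(J_1,J_2):X\longrightarrow N_*\oplus_1L_1,\qquad
 S_1:N_*\longrightarrow Y^{**},\qquad S_2:L_1\longrightarrow Y^{**}
\]
such that
\[
 A=S_1J_1+S_2J_2,\qquad\|J\|\le\Lip(f),\qquad\|S_1\|,\|S_2\|\le\Lip(g).
\]
If \(N\) is atomic, then \(J_2=0\). If \(g\) is invariant under translations by a
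closed subspace \(H\subset N_*\), then \(S_1\) vanishes on \(H\).
\end{proposition}

\begin{proof}
Partition \(\Omega\) into boxes by dividing each circle with index \(k\le n\) into
\(2^n\) equal dyadic arcs. Let \(E_n(\omega)\) be the box containing \(\omega\).
Choose Borel representatives of the functions
\(\mu_{x_k}^\ac\in L_1(\Omega;N_*)\), and extend this choice linearly to \(X_0\).
Apply the martingale convergence theorem to the functions
\(\|\mu_{x_k}^\ac(\cdot)-y\|\), with \(y\) in a countable dense subset of \(N_*\).
We find a point \(\omega\) such that, with
\(\chi_n=1_{E_n(\omega)}/m(E_n(\omega))\),
\begin{equation}\label{eq:lebesgue-point}
 \int\chi_n(\omega')\|\mu_x^\ac(\omega')-\mu_x^\ac(\omega)\|\,dm(\omega')
 \longrightarrow0\qquad(x\in X_0).
\end{equation}
Let \(\eta\) be as in Lemma~\ref{lem:derivative}, and let \(\mathcal L\) be the
Banach space ultrapower of \(\mathcal L(\eta)\) along \(\U\). For \(x\in X_0\), put
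\[
 J_1x=\mu_x^\ac(\omega)\in N_*,\qquad
 J_2x=(\chi_n\mu_x^\sg)_n\in\mathcal L.
\]
By \eqref{eq:lebesgue-point} and \eqref{eq:derivative-bound},
\[
 \|J_1x\|+\|J_2x\|=\lim_{n\to\U}\|\chi_n\mu_x\|\le\Lip(f)\|x\|.
\]
Thus, \(J\) extends to \(X\). With \(S\) from Lemma~\ref{lem:chain}, define
\[
 S_1y=w^*\text{-}\lim_{n\to\U}S(\chi_ny)\quad(y\in N_*),\qquad
 S_2\bigl((\varphi_n)_n\bigr)=w^*\text{-}\lim_{n\to\U}S\varphi_n
 \quad((\varphi_n)_n\in\mathcal L).
\]
Both maps have norm at most \(\Lip(g)\), and \(S_1\) vanishes on any subspace \(H\)
as in the statement. Equations~\eqref{eq:lebesgue-point} and \eqref{eq:chain}
give
\[
 S_1J_1x+S_2J_2x=w^*\text{-}\lim_{n\to\U}S(\chi_n\mu_x)=Ax\qquad(x\in X_0).
\]
The ultrapower \(\mathcal L\) is an abstract \(L_1\)-space. The range of \(J_2\)
lies in a separable closed sublattice of \(\mathcal L\), and such a sublattice is
isometric to a \(1\)-complemented subspace of \(L_1\). We may therefore replace
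\(\mathcal L\) by \(L_1\).

If \(N\) is atomic, then \(N_*\) is a separable dual space and has the
Radon--Nikod\'ym property. The difference quotients of \(h\) in each coordinate
direction then converge almost everywhere and boundedly. Hence,
\(D_kh\in L_1(\Omega;N_*)\) for all \(k\), and \(J_2=0\).
\end{proof}

\section{Lipschitz isomorphism and the flow of weights}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that \(X\ne0\). We first reduce to algebras with separable
predual. Let \(f:X\to N_*\) be a nonzero Lipschitz map. Its range is separable, so
there is \(\psi\in N_*^+\) such that \(f(X)\subset eN_*e\), where \(e=s(\psi)\).
The functionals \(a\psi\), \(a\in eNe\), are dense in \(eN_*e\). Choose a
countable set of elements \(a\in eNe\) for which the closure of the corresponding
functionals contains \(f(X)\). Let \(N_0\subset eNe\) be generated by \(e\) and the
orbits of these elements under the modular group of \(\psi\). Then \(N_0\) has
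separable predual, and by Takesaki's theorem it is the range of a
\(\psi\)-preserving normal conditional expectation. Thus, \(f(X)\) lies in a
\(1\)-complemented isometric copy of \((N_0)_*\). In parts (1) and (2), we may
therefore assume that \(N_*\) is separable. In part (3) this is automatic.

If \(N\) is not atomic, it has a nonzero diffuse direct summand. By
\cite[Lemma~2.1]{HU}, this summand has a faithful normal state with diffuse
centralizer. Hence, it contains a copy of \(L_\infty(0,1)\) that is the range of a
normal conditional expectation. We obtain contractions
\begin{equation}\label{eq:commutative-copy}
 \iota:L_1\longrightarrow N_*,\qquad\pi:N_*\longrightarrow L_1,\qquad
 \pi\iota=\id_{L_1}.
\end{equation}
Since \(L_1\simeq L_1\oplus L_1\), it follows that \(N_*\simeq N_*\oplus L_1\).
In the atomic case, the summand \(L_1\) is absent from
Proposition~\ref{prop:factorization}. In either case, that proposition gives a
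linear factorization of \(A:X\to Y^{**}\) through \(N_*\).

\smallskip
\noindent\emph{Embeddings and retracts.}
Let \(f\) be a bi-Lipschitz embedding, and let \(A:X\to\ell_\infty\) be a linear
isometry. Extend \(A\circ f^{-1}\) coordinatewise to a map
\(g:N_*\to\ell_\infty\) with \(\Lip(g)=\Lip(f^{-1})\).
Proposition~\ref{prop:factorization} gives
\[
 \Lip(f^{-1})^{-1}\|x\|\le\|Jx\|\le\Lip(f)\|x\|\qquad(x\in X).
\]
This proves (1). For (2), take \(Y=X\) and \(A=\id_X\), and compose the linear
factorization with a projection from \(X^{**}\) onto \(X\).

\smallskip
\noindent\emph{Lipschitz isomorphisms.}
Assume the hypotheses of (3). By (2), we may suppose that \(X=Q(N_*)\) for a
bounded linear projection \(Q\). Let \(f:N_*\to X\) be a Lipschitz isomorphism.
Apply Proposition~\ref{prop:factorization} to \(f\), regarded as a map into
\(N_*\), and to \(g=f^{-1}\circ Q\). The map \(g\) is invariant under \(\ker Q\),
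so \(S_1=S_1Q\). Composing with a projection from \((N_*)^{**}\) onto \(N_*\), we
obtain
\begin{equation}\label{eq:identity-splitting}
 \id_{N_*}=B+C_2C_1,\qquad
 C_1:N_*\longrightarrow L_1,\quad C_2:L_1\longrightarrow N_*,
\end{equation}
where \(B\) factors linearly through \(X\). If \(N\) is atomic, then \(C_1=0\), and
\(N_*\) is isomorphic to a complemented subspace of \(X\). We show that the same
holds when \(N\) is not atomic, by an averaging argument in the style of Gordon
and Lewis \cite{GL}.

Let \(k=2^n\), and identify \(N\) with \(\mathbb M_k\otimes N\). For a real
\(k\times k\) matrix \(u\), use \eqref{eq:commutative-copy} to define
\(\iota_u:L_1\to N_*\) and \(\pi_u:N_*\to L_1\) by
\[
 (\iota_u\phi)\Bigl(\sum_{i,j}e_{ij}\otimes a_{ij}\Bigr)
 =\sum_{i,j}u_{ij}(\iota\phi)(a_{ij}),\qquad
 \pi_u\psi=\pi\bigl(\psi(u\otimes\cdot)\bigr).
\]
The norm of \(\iota_u\) is at most the trace norm of \(u\). If \(u\) is orthogonal,
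then \(\|\pi_u\|\le1\) and \(\pi_u\iota_u=k\,\id_{L_1}\).
Let \(\mathcal O\) be the set of \(n\)-fold tensor products of the matrices
\[
 \begin{pmatrix}1&0\\0&1\end{pmatrix},\quad
 \begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad
 \begin{pmatrix}0&1\\1&0\end{pmatrix},\quad
 \begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]
Its \(k^2\) elements are orthogonal matrices. They are mutually orthogonal in
the Hilbert--Schmidt inner product and have Hilbert--Schmidt norm \(\sqrt k\).
For a real matrix \((\gamma_{ij})\) and independent random signs
\(\varepsilon_i,\varepsilon'_j\), Parseval's identity and two applications of
Khintchine's inequality give
\[
 \frac1{k^2}\sum_{u\in\mathcal O}\Bigl|\sum_{i,j}u_{ij}\gamma_{ij}\Bigr|
 \le\frac1{\sqrt k}\Bigl(\sum_{i,j}\gamma_{ij}^2\Bigr)^{1/2}
 \le\frac2{\sqrt k}\,
   \E\Bigl|\sum_{i,j}\varepsilon_i\varepsilon'_j\gamma_{ij}\Bigr|.
\]
Apply this pointwise to the functions \(\gamma_{ij}=C_1\iota_{e_{ij}}\phi\in L_1\),
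and integrate. The matrix \((\varepsilon_i\varepsilon'_j)\) has trace norm \(k\).
Hence,
\[
 \frac1{k^2}\sum_{u\in\mathcal O}\|C_1\iota_u\phi\|
 \le2\sqrt k\,\|C_1\|\|\phi\|\qquad(\phi\in L_1).
\]
Together with \eqref{eq:identity-splitting}, this gives
\[
 \Bigl\|\id_{L_1}-\frac1{k^3}\sum_{u\in\mathcal O}\pi_uB\iota_u\Bigr\|
 \le\frac{2\|C_1\|\|C_2\|}{\sqrt k}.
\]
For large \(k\), the sum \(\sum_u\pi_uB\iota_u\) is therefore invertible.
By the theorems of Enflo and Starbird \cite{ES} (see also \cite{Kalton}), if a
finite sum of operators on \(L_1\) is invertible, then \(\id_{L_1}\) factors
through one of the summands. Thus, \(\id_{L_1}\) factors through \(X\), and
\(X\simeq X\oplus L_1\). By \eqref{eq:identity-splitting}, the space \(N_*\) is
isomorphic to a complemented subspace of \(X\).

Finally, \(N\cong\mathbb M_2(N)\) yields a sequence of orthogonal projections
\(e_n\in N\) with \(e_nNe_n\cong N\). Hence, \(N_*\) contains a complemented copy
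of \(\ell_1(N_*)\), and so \(N_*\simeq\ell_1(N_*)\). Since \(X\) and \(N_*\) are
isomorphic to complemented subspaces of each other, Pe\l czy\'nski's
decomposition method gives \(X\simeq N_*\).
\end{proof}

We now pass to complex scalars. If a complex space \(E\) is regarded as a real
space, then its complexification is \(E\oplus\overline E\). The adjoint operation
identifies \(L_p(N)\) with its complex conjugate. Consequently, a real-linear
embedding of \(E\) into \(L_p(N)\) induces a complex-linear embedding of
\(E\oplus\overline E\) into \(L_p(N)\oplus L_p(N)\). Its range is complemented if
the range of the original embedding is.

\begin{corollary}\label{cor:preduals}
Let \(M,N\) be von Neumann algebras whose preduals are separable and Lipschitz
isomorphic. Then \(\ell_1(M_*)\) and \(\ell_1(N_*)\) are complex-linearly
isomorphic. If each predual is complex-linearly isomorphic to its square, then
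\(M_*\) and \(N_*\) are complex-linearly isomorphic. This applies in particular
when \(M\) and \(N\) are properly infinite.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:main}(2) and the preceding observation, each of
\(M_*\oplus M_*\) and \(N_*\oplus N_*\) is complex-linearly isomorphic to a
complemented subspace of the other. Both conclusions follow from
Pe\l czy\'nski's decomposition method. For properly infinite \(N\), the predual is
isomorphic to its square because \(N\cong\mathbb M_2(N)\).
\end{proof}

\begin{corollary}\label{cor:nonembedding}
The trace class admits no bi-Lipschitz embedding into the predual of a finite
von Neumann algebra. The separable predual of a nonzero type~III algebra admits no
bi-Lipschitz embedding into the predual of a semifinite algebra.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:main}(1), a bi-Lipschitz embedding into \(N_*\) yields a
complex-linear embedding into \((N\oplus N)_*\). Such embeddings are excluded by
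\cite{HRS} in the first case and by \cite{HS} in the second.
\end{proof}

Every finite subset of the trace class embeds into \(R_*\) with distortion
arbitrarily close to \(1\). Thus, in contrast to \(L_1\), bi-Lipschitz
embeddability of a separable Banach space into \(R_*\) is not determined by its
finite subsets.

Let \(\mathcal F(M)\) denote the flow of weights of \(M\), that is, the center of
the continuous core with the dual action. Following \cite{GHZ}, write
\(\mathcal F(N)\to\mathcal F(M)\) when some normal unital positive map from the
first center to the second intertwines the actions.

\begin{corollary}\label{cor:flows}
Let \(M\) and \(N\) be nonzero hyperfinite type~III algebras with separable
preduals.
\begin{enumerate}
\item There is a bi-Lipschitz embedding of \(M_*\) into \(N_*\) exactly when
\(\mathcal F(N)\to\mathcal F(M)\).
\item Let \(1\le p<\infty\), \(p\ne2\). Then \(L_p(M)\) and \(L_p(N)\) are Lipschitz
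isomorphic exactly when both \(\mathcal F(N)\to\mathcal F(M)\) and
\(\mathcal F(M)\to\mathcal F(N)\).
\end{enumerate}
\end{corollary}

\begin{proof}
By \cite[Theorem~1.1]{GHZ}, both statements hold for complex-linear embeddings and
isomorphisms. A bi-Lipschitz embedding of \(M_*\) into \(N_*\) gives a
complex-linear embedding into \(N_*\oplus N_*\), by Theorem~\ref{thm:main}(1).
The latter space is complex-linearly isomorphic to \(N_*\), which proves (1).
For \(p=1\), part (2) follows from Corollary~\ref{cor:preduals}. For \(p>1\), the
proof of that corollary applies with Theorem~\ref{thm:main}(2) replaced by the
theorem of Heinrich and Mankiewicz \cite{HeM}: two Lipschitz isomorphic separable
reflexive spaces are isomorphic to complemented subspaces of each other.
\end{proof}

In particular, the continuum of pairwise nonisomorphic preduals of hyperfinite
\(\mathrm{III}_0\) factors in \cite{GHZ} consists of spaces that are pairwise not
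Lipschitz isomorphic. By Theorem~\ref{thm:main}(3), each of them, as well as
\(R_*\), is determined by its Lipschitz structure among all Banach spaces
complemented in their biduals. We have not decided whether Lipschitz isomorphic
preduals are linearly isomorphic without the hypothesis on squares in
Corollary~\ref{cor:preduals}. Our proofs use arbitrarily small scales, so they
give no information about uniform homeomorphisms.

\begin{thebibliography}{99}
\bibitem{Aharoni} I. Aharoni, \emph{Every separable metric space is Lipschitz
equivalent to a subset of \(c_0^+\)}, Israel J. Math. \textbf{19} (1974), 284--291.
\bibitem{GAlberti} G. Alberti, \emph{Rank one property for derivatives of
functions with bounded variation}, Proc. Roy. Soc. Edinburgh Sect. A
\textbf{123} (1993), 239--274.
\bibitem{PAlberti} P. M. Alberti, \emph{A note on the transition probability over
\(C^*\)-algebras}, Lett. Math. Phys. \textbf{7} (1983), 25--32.
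\bibitem{ASW} R. Ayoush, D. Stolyarov and M. Wojciechowski,
\emph{Alberti's type rank one theorem for martingales}, arXiv:2307.11381 (2023).
\bibitem{BL} Y. Benyamini and J. Lindenstrauss, \emph{Geometric Nonlinear
Functional Analysis, Vol.~1}, Amer. Math. Soc. Colloq. Publ. \textbf{48}, 2000.
\bibitem{CK} J. Cheeger and B. Kleiner, \emph{Differentiating maps into \(L^1\),
and the geometry of BV functions}, Ann. of Math. (2) \textbf{171} (2010),
1347--1385.
\bibitem{Choi} M.-D. Choi, \emph{A Schwarz inequality for positive linear maps on
\(C^*\)-algebras}, Illinois J. Math. \textbf{18} (1974), 565--574.
\bibitem{DPR} G. De Philippis and F. Rindler, \emph{On the structure of
\(\mathcal A\)-free measures and applications}, Ann. of Math. (2) \textbf{184}
(2016), 1017--1039.
\bibitem{ES} P. Enflo and T. W. Starbird, \emph{Subspaces of \(L^1\) containing
\(L^1\)}, Studia Math. \textbf{65} (1979), 203--225.
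\bibitem{GHZ} C. Gao, J. Huang and Y. Zhu, \emph{Banach isomorphism between
separable \(L_p\)-spaces, \(1\le p\ne2<\infty\), associated with hyperfinite
type III von Neumann algebras}, arXiv:2611.13507 (2026).
\bibitem{GL} Y. Gordon and D. R. Lewis, \emph{Absolutely summing operators and
local unconditional structures}, Acta Math. \textbf{133} (1974), 27--48.
\bibitem{HJX} U. Haagerup, M. Junge and Q. Xu, \emph{A reduction method for
noncommutative \(L_p\)-spaces and applications}, Trans. Amer. Math. Soc.
\textbf{362} (2010), 2125--2165.
\bibitem{HRS} U. Haagerup, H. P. Rosenthal and F. A. Sukochev, \emph{Banach
embedding properties of non-commutative \(L^p\)-spaces}, Mem. Amer. Math. Soc.
\textbf{163} (2003), no.~776.
\bibitem{HeM} S. Heinrich and P. Mankiewicz, \emph{Applications of ultrapowers to
the uniform and Lipschitz classification of Banach spaces}, Studia Math.
\textbf{73} (1982), 225--251.
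\bibitem{HU} C. Houdayer and Y. Ueda, \emph{Asymptotic structure of free product
von Neumann algebras}, Math. Proc. Cambridge Philos. Soc. \textbf{161} (2016),
489--516.
\bibitem{HS} J. Huang and F. Sukochev, \emph{\(L_p\)-spaces, \(0<p\ne2<\infty\),
associated with type III and semifinite von Neumann algebras are not isomorphic},
arXiv:2610.11055 (2026).
\bibitem{JMS} W. B. Johnson, B. Maurey and G. Schechtman, \emph{Non-linear
factorization of linear operators}, Bull. Lond. Math. Soc. \textbf{41} (2009),
663--668.
\bibitem{Kalton} N. J. Kalton, \emph{The endomorphisms of \(L_p\)
\((0\le p\le1)\)}, Indiana Univ. Math. J. \textbf{27} (1978), 353--381.
\bibitem{MV} A. Massaccesi and D. Vittone, \emph{An elementary proof of the
rank-one theorem for BV functions}, J. Eur. Math. Soc. \textbf{21} (2019),
3255--3258.
\bibitem{OpenAI} OpenAI, \emph{Lipschitz equivalent separable Banach spaces need
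not be linearly isomorphic}, preprint, September 2026,
\url{https://github.com/openai/math}.
\bibitem{Takesaki} M. Takesaki, \emph{Theory of Operator Algebras I}, Springer,
New York, 1979.
\bibitem{Uhlmann} A. Uhlmann, \emph{The ``transition probability'' in the state
space of a \(*\)-algebra}, Rep. Math. Phys. \textbf{9} (1976), 273--279.
\end{thebibliography}
\end{document}
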